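\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\e}{\mathrm e}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}

\title{The optimal rigidity range for Liouville-type equations on closed manifolds with positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all parameters $\lambda_1\in\mathbb R$, $\lambda_2>0$ for which the equation
\[\Delta^2u-\lambda_1\kappa\Delta u+\lambda_2\kappa^2(1-\e^{4u})=0\]
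is rigid on every closed manifold $(M^4,g)$ with $\Ric\geqslant3\kappa g$, $\kappa>0$. If $\lambda_2\leqslant\min\{4+\lambda_1,6\}$, the only nonzero solutions are the standard ones on the round sphere, at $(\lambda_1,\lambda_2)=(2,6)$. For all other parameters, some such manifold carries a nonconstant solution. In particular, a conjecture of Ma, Wu and Zhou is true. The proof reduces the problem to the sphere by rearrangement, and it works in all even dimensions. As applications, we obtain an Obata-type theorem for the critical $Q$-curvature in every even dimension and sharp Onofri-type inequalities under a Ricci lower bound.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Throughout, $(M^n,g)$ is a smooth, closed, connected Riemannian manifold and $\Delta=\operatorname{div}\nabla$. We write $\Vol(M)$ for the Riemannian volume. Integrals over $M$, and the measure $|A|$ of a subset, refer to the Riemannian measure divided by $\Vol(M)$. The round sphere of radius $r$ in $\mathbb R^{n+1}$ is $\Sp^n(r)$, and $\Sp^n=\Sp^n(1)$.

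For $\kappa>0$ and $\lambda_2>0$, consider the equation
\begin{equation}\label{eq:four}
\Delta^2u-\lambda_1\kappa\Delta u+\lambda_2\kappa^2(1-\e^{4u})=0\quad\text{on }(M^4,g).
\end{equation}
Our first result gives its exact range of rigidity.

\begin{theorem}\label{thm:four}
Let $\kappa>0$, $\lambda_1\in\mathbb R$ and $\lambda_2>0$.
\begin{itemize}
\item[(i)] Let $\lambda_2\leqslant\min\{4+\lambda_1,6\}$ and $\Ric\geqslant3\kappa g$. If \eqref{eq:four} has a $C^4$ solution $u\not\equiv0$, then $(\lambda_1,\lambda_2)=(2,6)$, $(M,g)$ is isometric to $\Sp^4(1/\sqrt\kappa)$, and
\[u(p)=-\log\big(\cosh t+\sqrt\kappa\,\langle\xi,p\rangle\sinh t\big)\quad\text{for some }\xi\in\Sp^4,\ t>0.\]
\item[(ii)] Let $\lambda_2>\min\{4+\lambda_1,6\}$. Then there is a smooth metric on the $4$-sphere, with sectional curvature at least $\kappa$, for which \eqref{eq:four} has a nonconstant smooth solution.
\end{itemize}
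\end{theorem}

Ma--Wu--Zhou \cite{MWZ} proved (i) for $-2<\lambda_1\leqslant2$ and $\lambda_2\leqslant L_1(\lambda_1)$. Their algebraic function $L_1$ vanishes at $-2$, and it reaches $4+\lambda_1$ only for $\lambda_1\geqslant\frac2{129}(\sqrt{18673}-64)\approx1.13$. They conjectured rigidity in the rest of the triangle $-4<\lambda_1\leqslant2$, $0<\lambda_2\leqslant4+\lambda_1$. Theorem \ref{thm:four} proves the conjecture, adds the half-strip $\lambda_1>2$, $\lambda_2\leqslant6$, and shows that no further point can be added.

We deduce Theorem \ref{thm:four} from a result in dimension $n=2m\geqslant4$, where we normalize $\kappa=1$. For $\ba=(a_1,\dots,a_{m-1})$ with all $a_j>-n$, consider
\begin{equation}\label{eq:main}
P_\ba u+\lambda(1-\e^{nu})=0\quad\text{on }(M^n,g),\qquad P_\ba:=-\Delta\prod_{j=1}^{m-1}(-\Delta+a_j).
\end{equation}
Put $b_j=j(n-1-j)$, so that $P_\bb$ is the critical GJMS operator when $\Ric=(n-1)g$. Let $\mu_k=k(k+n-1)$ be the eigenvalues of $-\Delta$ on $\Sp^n$, and define
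\begin{equation}\label{eq:threshold}
r_k=\prod_{j=1}^{m-1}\frac{\mu_k+a_j}{\mu_k+b_j},\qquad \lambda_*=(n-1)!\,\inf_{k\geqslant1}r_k .
\end{equation}
Since $r_k>0$ and $r_k\to1$, we have $0<\lambda_*\leqslant(n-1)!$. Note also that $(n-1)!\,r_1=\prod_j(n+a_j)$.

\begin{theorem}\label{thm:main}
Let $n=2m\geqslant4$, and let $a_j>-n$ for all $j$.
\begin{itemize}
\item[(i)] Let $0<\lambda\leqslant\lambda_*$ and $\Ric\geqslant(n-1)g$. If \eqref{eq:main} has a $C^n$ solution $u\not\equiv0$, then $\lambda=(n-1)!$, $P_\ba=P_\bb$, $(M,g)$ is isometric to $\Sp^n$, and
\begin{equation}\label{eq:bubble}
u(p)=-\log\big(\cosh t+\langle\xi,p\rangle\sinh t\big)\quad\text{for some }\xi\in\Sp^n,\ t>0.
\end{equation}
\item[(ii)] Let $\lambda>(n-1)!\min\{r_1,1\}$. Then there is a smooth metric on the $n$-sphere, with sectional curvature at least $1$, for which \eqref{eq:main} has a nonconstant smooth solution.
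\end{itemize}
\end{theorem}

\begin{remark}\label{rem:gap}
If $a_j\leqslant b_j$ for all $j$, or $a_j\geqslant b_j$ for all $j$, then $r_k$ is monotone in $k$ and the thresholds in (i) and (ii) coincide. This is always the case for $n=4$, where $b_1=2$ and $\lambda_*=\min\{4+a_1,6\}$. For $n\geqslant6$ it can happen that $\inf r_k<\min\{r_1,1\}$. For those $\ba$ we do not determine the exact threshold.
\end{remark}

We give two applications. The first concerns Branson's $Q$-curvature of order $n$.

\begin{corollary}\label{cor:Obata}
Let $(M^n,g)$ be a closed Einstein manifold of positive scalar curvature and even dimension $n\geqslant4$. If $\hat g=\e^{2u}g$ is a smooth metric with constant $Q$-curvature of order $n$, then $\hat g$ is Einstein. Moreover, $u$ is constant unless $(M,g)$ is a round sphere.
\end{corollary}

\begin{theorem}\label{thm:Onofri}
Under the assumptions of Theorem \ref{thm:main}(i), every $f\in H^m(M)$ satisfies
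\begin{equation}\label{eq:Onofri}
2n\lambda\Big(\log\int_M\e^f-\int_Mf\Big)\leqslant\int_MfP_\ba f .
\end{equation}
A nonconstant $f$ gives equality if and only if $\lambda=(n-1)!$, $P_\ba=P_\bb$, $(M,g)$ is isometric to $\Sp^n$, and $f=nu+C$ with $u$ as in \eqref{eq:bubble}.
\end{theorem}

\begin{remark}
For $M=\Sp^n$ and $\ba=\bb$, this is Beckner's inequality \cite{Bec}. For $n=4$ it is stated on the sphere in \cite{MWZ}. The passage from rigidity to \eqref{eq:Onofri} is a standard minimization, which in dimension four could also start from the theorem of \cite{MWZ}.
\end{remark}

We now review earlier work. For second-order equations, rigidity under positive curvature goes back to Obata \cite{Oba} and Bidaut-V\'eron--V\'eron \cite{BV}. The Liouville equation on surfaces was treated by Dolbeault--Esteban--Jankowiak \cite{DEJ}. On the round sphere, the following theorem holds in all dimensions; see also Lin \cite{Lin} and Wei--Xu \cite{WX}.

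\begin{theorem}[Chang--Yang \cite{CY}]\label{thm:CY}
The nonzero smooth solutions of $P_\bb u+(n-1)!\,(1-\e^{nu})=0$ on $\Sp^n$ are the functions \eqref{eq:bubble}.
\end{theorem}

Gui--Hu--Li--Wei--Xie--Ye \cite{GHL} recently showed that on $\Sp^n$, with $\ba=\bb$, equation \eqref{eq:main} has only the zero solution for $0<\lambda\leqslant2(n-1)!$, $\lambda\neq(n-1)!$. So the unit sphere alone does not detect the threshold in part (ii) of our theorems.

On Einstein manifolds, V\'etois \cite{Vet} proved uniqueness for the fourth-order $Q$-curvature. Case \cite{Cas} and Li--Wei \cite{LW} extended his argument, and \cite{MWZ} replaced the Einstein condition by a Ricci lower bound. The extension to higher orders was raised by Case--Gover \cite[Section 4.2]{CG}, and Lin--Wu \cite{LWu} settled order six. Thus Corollary \ref{cor:Obata} was known for $n=4,6$. To our knowledge it is new for $n\geqslant8$. We do not treat $Q$-curvatures of order less than $n$.

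These results on Einstein manifolds, and those of \cite{MWZ}, come from Obata-type identities combined with pointwise estimates. The pointwise estimate in \cite{MWZ} requires $\lambda_1>-2$. We use instead a comparison of integrals of rearrangements, which is valid for $-\Delta+c$ whenever $c>-n$. The technique is due to Talenti \cite{Tal}. See \cite{Bae} for comparisons in integrated form, \cite{CLM,MV} for positive Ricci curvature, and \cite{FK} for an iterated version. Lin--Lucia \cite{LL} and Lucia \cite{Luc} used the isoperimetric profile to prove uniqueness for second-order mean field equations on surfaces. On the sphere we use the Kazdan--Warner identity \cite{KW} and Gegenbauer expansions, as is customary for axially symmetric solutions \cite{FFGG,GHX}. The two main new steps are the reduction to monotone solutions on the sphere (Proposition \ref{prop:reduction}) and the positivity of all derivatives of their densities (Proposition \ref{prop:absolute}).

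We fix some notation on $\Sp^n$. Let $x=\cos\theta$, where $\theta$ is the distance to the north pole. A function of $x$ is called \emph{zonal}, and a zonal function is called \emph{monotone} if it is nondecreasing in $x$. We also use the coordinate $s\in[0,1]$, the normalized measure of the cap of radius $\theta$ about the north pole. Monotone functions are nonincreasing in $s$. A prime denotes $d/dx$ and a dot denotes $d/ds$.

Section \ref{sec:estimate} contains the rearrangement estimate. Section \ref{sec:reduction} uses it to turn a nonconstant solution on $M$ into a monotone solution on $\Sp^n$. In Section \ref{sec:rigidity} we derive an identity for such solutions and prove the rigidity statements. Section \ref{sec:Onofri} treats the Onofri-type inequality and the optimality of the range.

\section{An estimate of the decreasing rearrangement}\label{sec:estimate}

From now on $n=2m\geqslant4$, $\Ric\geqslant(n-1)g$, $a_j>-n$, and $P=P_\ba$. By Lichnerowicz's theorem, the nonzero eigenvalues of $-\Delta$ are at least $n$. Hence every factor of $P$ is positive and invertible on functions of mean zero. Inverses are always taken on such functions, on $\Sp^n$.

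Let $I(s)$ be the boundary area of the cap of measure $s$, divided by $\Vol(\Sp^n)$. Then $|\nabla s|=I(s)$, and $I(s)$ is comparable to $\min\{s,1-s\}^{(n-1)/n}$. For a continuous zonal function $h$, put
\[\widehat h(s)=\int_0^sh(\tau)\,d\tau .\]
If $h$ has mean zero and $c>-n$, then $W=(-\Delta+c)^{-1}h$ is zonal, and it is $C^1$ by elliptic $L^q$ estimates. Integration over caps gives
\begin{equation}\label{eq:model}
-I^2\dot W+c\widehat W=\widehat h\quad\text{on }(0,1).
\end{equation}

For $f\in C(M)$, let $f^*$ be the continuous monotone function on $\Sp^n$ with the same distribution as $f$. We use the standard facts
\[\|f_1^*-f_2^*\|_\infty\leqslant\|f_1-f_2\|_\infty,\qquad\int_Af\leqslant\widehat{f^*}(|A|).\]
For $f\in C(M)$ and a continuous zonal $h$, we write
\[f\prec h\quad\text{if $f$ and $h$ have mean zero and }\widehat{f^*}\leqslant\widehat h\text{ on }[0,1].\]

The geometric input is the L\'evy--Gromov inequality, in the form due to B\'erard--Besson--Gallot \cite{BBG}.

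\begin{lemma}[\cite{BBG}]\label{lem:BBG}
Let $D$ be the diameter of $M$, and let
\[\beta=\Big(\int_0^{\pi/2}\cos^{n-1}t\,dt\Big/\int_0^{D/2}\cos^{n-1}t\,dt\Big)^{1/n}.\]
Every open set $\Omega\subset M$ with smooth boundary satisfies $\operatorname{Area}(\partial\Omega)\geqslant\beta I(|\Omega|)\Vol(M)$.
\end{lemma}

By the theorems of Myers and Cheng \cite{Che}, $\beta\geqslant1$, with equality only if $M$ is isometric to $\Sp^n$. The next lemma is Talenti's estimate in this setting.

\begin{lemma}\label{lem:Talenti}
Let $w\in C^2(M)$, $c\in\mathbb R$ and $f=(-\Delta+c)w$. Then $w^*$ is Lipschitz on $\Sp^n$, and
\begin{equation}\label{eq:Talenti}
0\leqslant-\beta^2I^2\,\frac{dw^*}{ds}\leqslant\widehat{f^*}-c\,\widehat{w^*}\quad\text{a.e. on }(0,1).
\end{equation}
\end{lemma}

\begin{proof}
We first prove that, for $0<s_1<s_2<1$,
\begin{equation}\label{eq:Talenti-int}
\beta^2\big(w^*(s_1)-w^*(s_2)\big)\leqslant\int_{s_1}^{s_2}I^{-2}\big(\widehat{f^*}-c\,\widehat{w^*}\big)\,ds .
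\end{equation}
Both sides are continuous in $w\in C^2(M)$, so we may assume that $w$ is a smooth Morse function. Then $\nu(t)=|\{w>t\}|$ is a decreasing homeomorphism of $[\min w,\max w]$ onto $[0,1]$, with inverse $w^*$. Away from the finitely many critical values, $\nu$ is $C^1$ and
\[\frac{d\nu}{dt}=-\int_{\{w=t\}}|\nabla w|^{-1}<0,\]
where the area measure is also divided by $\Vol(M)$. At a regular value $t$, put $s=\nu(t)$. Lemma \ref{lem:BBG}, the Cauchy--Schwarz inequality and the divergence theorem give
\[\beta^2I(s)^2\leqslant-\frac{d\nu}{dt}\int_{\{w=t\}}|\nabla w|=-\frac{d\nu}{dt}\int_{\{w>t\}}(f-cw)\leqslant-\frac{d\nu}{dt}\big(\widehat{f^*}(s)-c\,\widehat{w^*}(s)\big).\]
Dividing by $-I^2\,d\nu/dt$ and integrating in $s$ yields \eqref{eq:Talenti-int}.

It follows that $w^*$ is locally Lipschitz on $(0,1)$ and satisfies \eqref{eq:Talenti}. Taking $c=0$ and using $\int_M\Delta w=0$, we find
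\[|\nabla w^*|=I\,|dw^*/ds|\leqslant\|\Delta w\|_\infty\min\{s,1-s\}/I(s),\]
which is bounded.
\end{proof}

The following comparison allows negative values of $c$.

\begin{lemma}\label{lem:resolvent}
Let $c>-n$, and let $w\in C^2(M)$ have mean zero. If $(-\Delta+c)w\prec h$, then $w\prec W:=(-\Delta+c)^{-1}h$.
\end{lemma}

\begin{proof}
The function $Z=\widehat{w^*}-\widehat W$ belongs to $C^1[0,1]$ and vanishes at $0$ and $1$. Its derivative is locally Lipschitz on $(0,1)$. By \eqref{eq:Talenti}, \eqref{eq:model} and $\beta\geqslant1$,
\[-I^2\ddot Z+cZ\leqslant0\quad\text{a.e.}\]
Let $\phi=\widehat x$. Then $\phi\in C^1[0,1]$ and $\phi>0$ on $(0,1)$. Since $-\Delta x=nx$, we have $-I^2\ddot\phi=n\phi$.

Suppose that $\{Z>0\}$ has a component $(s_1,s_2)$. Almost everywhere on it,
\[\frac d{ds}\big(\dot Z\phi-Z\dot\phi\big)=\ddot Z\phi-Z\ddot\phi\geqslant(c+n)I^{-2}Z\phi>0 .\]
However, $\dot Z\phi-Z\dot\phi$ is nonnegative at $s_1$ and nonpositive at $s_2$. This contradiction gives $Z\leqslant0$.
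\end{proof}

Applying the lemma to each factor of $P$ gives the estimate we need. Its conclusion compares the derivatives of $u^*$ and $U$ pointwise.

\begin{proposition}\label{prop:compare}
Let $u\in C^n(M)$ satisfy $Pu\prec h$, and let $U=P^{-1}h$. Then $U-\beta^2u^*$ is monotone. In particular, $U-u^*$ and $U$ are monotone.
\end{proposition}

\begin{proof}
Put $w_0=-\Delta u$, $W_0=-\Delta U$, and for $1\leqslant j\leqslant m-1$ put
\[w_j=(-\Delta+a_j)w_{j-1},\qquad W_j=(-\Delta+a_j)W_{j-1}.\]
These functions are continuous with mean zero, and $w_{m-1}=Pu\prec h=W_{m-1}$. By Lemma \ref{lem:resolvent} and downward induction, $w_0\prec W_0$. Now \eqref{eq:Talenti} and \eqref{eq:model} with $c=0$ give
\[-\beta^2I^2\,\frac{du^*}{ds}\leqslant\widehat{w_0^*}\leqslant\widehat{W_0}=-I^2\dot U\quad\text{a.e.}\qedhere\]
\end{proof}

This is the information needed to pass through the normalized exponential. For a continuous zonal $V$, write
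\[\sigma_V=\e^{nV}\Big/\int_{\Sp^n}\e^{nV}.\]

\begin{lemma}\label{lem:exp}
Let $V,W$ be continuous zonal functions such that $V-W$ is monotone. Then $\widehat{\sigma_V}\geqslant\widehat{\sigma_W}$. If $V-W$ is not constant, then $\widehat{\sigma_V}-\widehat{\sigma_W}\geqslant c_0s(1-s)$ for some $c_0>0$.
\end{lemma}

\begin{proof}
We may assume that $V-W$ is not constant. The ratio $\sigma_V/\sigma_W$ is nonconstant and nonincreasing in $s$, and both densities have integral $1$. So the ratio is greater than $1$ at $s=0$ and less than $1$ at $s=1$. Therefore $Z=\widehat{\sigma_V}-\widehat{\sigma_W}$ is first nondecreasing and then nonincreasing, with $Z(0)=Z(1)=0$ and $\dot Z(0)>0>\dot Z(1)$. Hence $Z/(s(1-s))$ extends to a positive continuous function on $[0,1]$.
\end{proof}

\section{Reduction to monotone solutions on the sphere}\label{sec:reduction}

Up to additive constants, solutions of \eqref{eq:main} are the critical points of
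\[J_\lambda(v)=\frac12\int_MvPv-\frac\lambda n\Big(\log\int_M\e^{nv}-n\int_Mv\Big),\qquad v\in H^m(M).\]
Let $H$ be the subspace of functions with mean zero. On $H$, the norm $\|v\|^2=\int_MvPv$ is equivalent to the $H^m$ norm. Fontana's version \cite{Fon} of the Adams inequality gives
\begin{equation}\label{eq:Fontana}
\log\int_M\e^v\leqslant\frac{\Vol(M)}{2\,n!\Vol(\Sp^n)}\int_Mv(-\Delta)^mv+C(M,g),\qquad v\in H.
\end{equation}
In particular, $v\mapsto\e^{nv}$ maps bounded subsets of $H$ to bounded subsets of every $L^q$, $q<\infty$. By elliptic regularity, critical points of $J_\lambda$ are smooth.

\begin{lemma}\label{lem:coercive}
Suppose that $0<\lambda\Vol(M)<(n-1)!\Vol(\Sp^n)$. Then $J_\lambda(v)\geqslant c\|v\|^2-C$ on $H$ for some $c,C>0$. Moreover, $J_\lambda$ has a minimizer which solves \eqref{eq:main}.
\end{lemma}

\begin{proof}
Let $\vartheta=\lambda\Vol(M)/((n-1)!\Vol(\Sp^n))$ and fix $\vartheta_1\in(\vartheta,1)$. We have $P\geqslant\vartheta_1(-\Delta)^m$ on all but finitely many eigenspaces of $-\Delta$. Write $v=v_1+v_2$, where $v_1$ is the projection of $v$ to the exceptional eigenspaces. Then $\|v_1\|_\infty\leqslant C\|v_1\|$, and \eqref{eq:Fontana} applied to $nv_2$ gives
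\[J_\lambda(v)\geqslant\frac12\|v_1\|^2-C\|v_1\|+\frac12\Big(1-\frac\vartheta{\vartheta_1}\Big)\|v_2\|^2-C .\]
This proves the lower bound. By \eqref{eq:Fontana} and Rellich's theorem, $v\mapsto\int_M\e^{nv}$ is weakly sequentially continuous on $H$. So a minimizer exists. It solves \eqref{eq:main} after we add a constant to make $\int_M\e^{nv}=1$.
\end{proof}

\begin{proposition}\label{prop:reduction}
Let $0<\lambda\leqslant(n-1)!$, and suppose that \eqref{eq:main} has a nonconstant $C^n$ solution $u$ on $M$. Then for some $\tilde\lambda\in(0,\lambda]$, the equation
\[PV+\tilde\lambda(1-\e^{nV})=0\quad\text{on }\Sp^n\]
has a smooth, nonconstant, monotone solution. Moreover, either $\tilde\lambda<\lambda$ or $M$ is isometric to $\Sp^n$.
\end{proposition}

\begin{proof}
For a continuous zonal $V$, put $T_\lambda V=\lambda P^{-1}(\sigma_V-1)$. A fixed point of $T_\lambda$ is smooth, and it solves \eqref{eq:main} on $\Sp^n$ after a constant is added.

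Integrating \eqref{eq:main} gives $\int_M\e^{nu}=1$, so $(Pu)^*=\lambda(\sigma_{u^*}-1)$. Let $V_0=T_\lambda u^*$. Since $u^*$ is Lipschitz, $V_0\in C^n(\Sp^n)$ by Schauder theory. By Proposition \ref{prop:compare}, the functions $V_0-\beta^2u^*$, $V_0-u^*$ and $V_0$ are monotone.

\textbf{Case 1: $V_0-u^*$ is constant.} Then $(1-\beta^2)u^*$ is monotone. Since $u^*$ is monotone and nonconstant, $\beta=1$, and $M$ is isometric to $\Sp^n$. Also $V_0=T_\lambda V_0$, so we can take $\tilde\lambda=\lambda$.

\textbf{Case 2: $V_0-u^*$ is not constant.} By Lemma \ref{lem:exp}, $\widehat{\sigma_{V_0}}-\widehat{\sigma_{u^*}}\geqslant c_0s(1-s)$. Also $\widehat{\sigma_{V_0}}-s\leqslant Cs(1-s)$, since the left side is $C^1$ and vanishes at $0$ and $1$. Hence we can fix $\tilde\lambda\in(0,\lambda)$, close to $\lambda$, such that
\[PV_0=\lambda(\sigma_{u^*}-1)\prec\tilde\lambda(\sigma_{V_0}-1).\]
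Define $V_{i+1}=T_{\tilde\lambda}V_i$. Proposition \ref{prop:compare}, applied with $M=\Sp^n$, shows that $V_1-V_0$ is monotone. If $V_{i-1}$ and $V_i-V_{i-1}$ are monotone, then $V_i$ is monotone and Lemma \ref{lem:exp} gives
\[PV_i=\tilde\lambda(\sigma_{V_{i-1}}-1)\prec\tilde\lambda(\sigma_{V_i}-1).\]
So $V_{i+1}-V_i$ is monotone. By induction, $V_i-u^*$ is monotone for all $i$.

It remains to extract a limit. The convexity of $v\mapsto\log\int\e^{nv}$ gives, on $\Sp^n$,
\[\frac{\tilde\lambda}n\Big(\log\int\e^{nV_{i+1}}-\log\int\e^{nV_i}\Big)\geqslant\tilde\lambda\int\sigma_{V_i}(V_{i+1}-V_i)=\int(V_{i+1}-V_i)PV_{i+1}.\]
Therefore
\[J_{\tilde\lambda}(V_{i+1})\leqslant J_{\tilde\lambda}(V_i)-\tfrac12\|V_{i+1}-V_i\|^2 .\]
Since $\tilde\lambda<(n-1)!$, Lemma \ref{lem:coercive} shows that $\|V_i\|$ is bounded and $\|V_{i+1}-V_i\|\to0$. By \eqref{eq:Fontana} and Jensen's inequality, $\sigma_{V_i}$ is bounded in $L^2$. So $V_{i+1}$ is bounded in $H^n(\Sp^n)$, which embeds compactly in $C(\Sp^n)$. A subsequence $V_{i_l}$ converges uniformly to some $V$, and $V_{i_l+1}\to T_{\tilde\lambda}V$. Hence $V=T_{\tilde\lambda}V$. Finally, $V-u^*$ is monotone, so $V$ is monotone and nonconstant.
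\end{proof}

\section{Rigidity: Proof of Theorems \ref{thm:four}(i) and \ref{thm:main}(i)}\label{sec:rigidity}

In this section, $V$ is a smooth, nonconstant, monotone solution of \eqref{eq:main} on $\Sp^n$ for some $\lambda>0$, and $\sigma=\e^{nV}$. We regard smooth zonal functions as smooth functions of $x\in[-1,1]$. Define
\[L_k=-(1-x^2)\frac{d^2}{dx^2}+(n+2k)x\frac d{dx}+\mu_k,\qquad\mathcal P_k=\prod_{j=0}^{m-1}(L_k+a_j),\qquad a_0:=0.\]
Then $L_0=-\Delta$, and $(L_kh)'=L_{k+1}h'$ because $\mu_{k+1}-\mu_k=n+2k$. Differentiating the equation $k$ times gives
\begin{equation}\label{eq:differentiated}
\mathcal P_kV^{(k)}=\lambda\sigma^{(k)},\qquad k\geqslant1.
\end{equation}
The operator $L_1-n$ is $-\Delta$ on the zonal functions of $\Sp^{n+2}$. So for $c>-n$ and $z\in C^\infty[-1,1]$, the strong maximum principle gives
\begin{equation}\label{eq:SMP}
(L_1+c)z\geqslant0,\quad(L_1+c)z\not\equiv0\quad\Longrightarrow\quad z>0\text{ on }[-1,1].
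\end{equation}
The next lemma compares $L_k$ with $L_1$.

\begin{lemma}\label{lem:modes}
Let $k\geqslant2$, $c>-n$ and $\omega=(1-x^2)^{(k-1)/2}$. Let $y,z\in C^\infty[-1,1]$ with $z>0$ on $[-1,1]$. If
\[(L_1+c)z+\omega\,(L_k+c)y>0\quad\text{on }(-1,1),\]
then $z+\omega y>0$ on $[-1,1]$.
\end{lemma}

\begin{proof}
Using $(1-x^2)\omega'=-(k-1)x\omega$, one computes
\begin{equation}\label{eq:conjugate}
L_1(\omega y)=\omega L_ky-\frac{(k-1)(k+n-1)}{1-x^2}\,\omega y .
\end{equation}
Suppose that $\min(z+\omega y)\leqslant0$. Since $\omega(\pm1)=0$, the minimum is attained at an interior point. At that point $(L_1+c)(z+\omega y)\leqslant0$, because $n+c>0$. But there $\omega y\leqslant-z<0$, so \eqref{eq:conjugate} and the hypothesis give $(L_1+c)(z+\omega y)>0$. This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:absolute}
For every $k\geqslant0$, $\sigma^{(k)}>0$ on $[-1,1]$.
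\end{proposition}

\begin{proof}
By \eqref{eq:differentiated}, $\mathcal P_1V'=n\lambda\sigma V'$, which is nonnegative and not identically zero. Applying \eqref{eq:SMP} to one factor at a time shows that
\[z_l:=\prod_{j=0}^{l-1}(L_1+a_j)V'>0\quad\text{on }[-1,1],\qquad0\leqslant l\leqslant m-1.\]
In particular, $V'=z_0>0$ and $\sigma'>0$.

Let $k\geqslant2$, and assume that $V',\dots,V^{(k-1)}\geqslant0$. By the chain rule,
\[\sigma^{(k)}=\sigma\big(nV^{(k)}+B_k\big),\qquad B_k\geqslant(nV')^k>0,\]
since $B_k$ is a polynomial in $V',\dots,V^{(k-1)}$ with nonnegative coefficients. It suffices to prove that $V^{(k)}\geqslant0$.

If this fails, then $t:=\max_{[-1,1]}(-\omega V^{(k)}/V')$ is positive, where $\omega=(1-x^2)^{(k-1)/2}$. The function $tV'+\omega V^{(k)}$ is nonnegative and has a zero. By \eqref{eq:differentiated},
\[\mathcal P_1(tV')+\omega\,\mathcal P_kV^{(k)}=\lambda\sigma\big[n(tV'+\omega V^{(k)})+\omega B_k\big]>0\quad\text{on }(-1,1).\]
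Apply Lemma \ref{lem:modes} successively for $l=m-1,\dots,0$, with
\[c=a_l,\qquad z=tz_l,\qquad y=\prod_{j=0}^{l-1}(L_k+a_j)V^{(k)}.\]
The last step gives $tV'+\omega V^{(k)}>0$ on $[-1,1]$, a contradiction.
\end{proof}

We turn to the integral identity. Let $Y_k$ be the zonal spherical harmonics, orthonormal and with positive leading coefficient in $x$. Since $\mu_k+b_j=(k+j)(k+n-1-j)$, we have
\[P_\bb Y_k=p_kY_k,\qquad PY_k=r_kp_kY_k,\qquad p_k:=k(k+1)\cdots(k+n-1),\qquad k\geqslant1.\]
Put $Xh=\langle\nabla x,\nabla h\rangle=(1-x^2)h'$. Integration by parts gives $\int Xh=n\int xh$. Here and below, unmarked integrals are over $\Sp^n$.

\begin{proposition}\label{prop:identity}
We have
\begin{equation}\label{eq:identity}
\sum_{k\geqslant1}\Big((n-1)!-\frac\lambda{r_k}\Big)\frac{A_k}{p_k}=0,\qquad A_k:=\Big(\int\sigma Y_k\Big)\Big(\int\sigma\,XY_k\Big),
\end{equation}
and $A_k>0$ for every $k\geqslant1$.
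\end{proposition}

\begin{proof}
Write the three-term recurrence as $xY_k=\gamma_kY_{k+1}+\gamma_{k-1}Y_{k-1}$. Since $2XY_k=\Delta(xY_k)+(n+\mu_k)xY_k$, we get
\[XY_k=-k\gamma_kY_{k+1}+(k+n-1)\gamma_{k-1}Y_{k-1}.\]
Hence every smooth $\Psi=\sum_{k\geqslant1}\psi_kY_k$ satisfies the Kazdan--Warner identity
\[\int X\Psi\,P_\bb\Psi=\sum_{k\geqslant1}\gamma_k\psi_k\psi_{k+1}\big[(k+n)p_k-kp_{k+1}\big]=0 .\]
Note that $\int\sigma=1$, and take $\Psi=(n-1)!\,P_\bb^{-1}(\sigma-1)$. The identity becomes $\int(\sigma-1)X\Psi=0$. Since $P_\bb x=n!\,x$, it follows that
\[\int\sigma X\Psi=\int X\Psi=n\int x\Psi=\int x\sigma .\]
On the other hand, $\int\sigma XV=\frac1n\int X\sigma=\int x\sigma$. Thus $\int\sigma X(\Psi-V)=0$. By the equation, the $k$-th coefficient of $\Psi-V$ is
\[\Big((n-1)!-\frac\lambda{r_k}\Big)\frac1{p_k}\int\sigma Y_k,\qquad k\geqslant1.\]
The expansion converges in $C^1$ because $\Psi-V$ is smooth. This proves \eqref{eq:identity}.

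For the signs, recall that the measure on $\Sp^n$ induces a positive multiple of $(1-x^2)^{m-1}dx$. Rodrigues' formula and the eigenvalue equation $-((1-x^2)^mY_k')'=\mu_k(1-x^2)^{m-1}Y_k$ give, with $c_k>0$,
\begin{align*}
(1-x^2)^{m-1}Y_k&=c_k\Big(-\frac d{dx}\Big)^k(1-x^2)^{k+m-1},\\
(1-x^2)^{m-1}XY_k&=\mu_kc_k\Big(-\frac d{dx}\Big)^{k-1}(1-x^2)^{k+m-1}.
\end{align*}
After integration by parts, the two factors of $A_k$ are positive multiples of
\[\int_{-1}^1\sigma^{(k)}(1-x^2)^{k+m-1}dx\quad\text{and}\quad\int_{-1}^1\sigma^{(k-1)}(1-x^2)^{k+m-1}dx .\]
Both are positive by Proposition \ref{prop:absolute}.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:main}(i)]
The only constant solution is $0$, so $u$ is nonconstant. Since $\lambda\leqslant\lambda_*\leqslant(n-1)!$, Proposition \ref{prop:reduction} provides a nonconstant monotone solution on $\Sp^n$ with parameter $\tilde\lambda\leqslant\lambda$. By \eqref{eq:threshold},
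\[\tilde\lambda\leqslant\lambda\leqslant(n-1)!\,r_k\quad\text{for all }k\geqslant1.\]
So every term in \eqref{eq:identity}, written for $\tilde\lambda$, is nonnegative, and therefore zero. Since $A_k>0$, we get $\tilde\lambda=\lambda=(n-1)!\,r_k$ for all $k$.

By Proposition \ref{prop:reduction}, $M$ is isometric to $\Sp^n$. Letting $k\to\infty$ gives $\lambda=(n-1)!$, and then $r_k=1$ for all $k$. The polynomials $\prod_j(\mu+a_j)$ and $\prod_j(\mu+b_j)$ thus agree at infinitely many points, so $P_\ba=P_\bb$. Now $u$ is smooth by elliptic regularity, and Theorem \ref{thm:CY} gives \eqref{eq:bubble}.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:four}(i)]
Replacing $g$ by $\kappa g$, we may assume that $\kappa=1$. The condition $0<\lambda_2\leqslant4+\lambda_1$ implies $\lambda_1>-4$. Apply Theorem \ref{thm:main}(i) with $n=4$, $a_1=\lambda_1$ and $\lambda=\lambda_2$, together with Remark \ref{rem:gap}.
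\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Corollary \ref{cor:Obata}]
Scale $g$ so that $\Ric=(n-1)g$. Then the critical GJMS operator of $g$ is $P_\bb$ and $Q_g=(n-1)!$; see \cite{Gov}. The transformation law of the $Q$-curvature reads
\[P_\bb u+(n-1)!=Q_{\hat g}\,\e^{nu}.\]
Integration shows that the constant $Q_{\hat g}$ is positive. After adding a constant to $u$, we may assume that $Q_{\hat g}=(n-1)!$. For $\ba=\bb$ we have $\lambda_*=(n-1)!$. By Theorem \ref{thm:main}(i), either $u=0$, or $M$ is the round sphere and $u$ is given by \eqref{eq:bubble}. In the second case $\hat g$ is the pullback of $g$ by a conformal diffeomorphism, so it is Einstein.
\end{proof}

\section{Geometric inequality and optimality: Proof of Theorems \ref{thm:Onofri}, \ref{thm:main}(ii) and \ref{thm:four}(ii)}\label{sec:Onofri}

We use the following part of Beckner's theorem \cite{Bec}: for $M=\Sp^n$, $\ba=\bb$ and $\lambda=(n-1)!$, the functions \eqref{eq:bubble} satisfy $J_\lambda(u)=0$.

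\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:Onofri}]
Inequality \eqref{eq:Onofri} says that $J_\lambda(f/n)\geqslant0$. Suppose first that $\lambda<\lambda_*$. Bishop's theorem gives $\Vol(M)\leqslant\Vol(\Sp^n)$, so by Lemma \ref{lem:coercive}, $J_\lambda$ has a minimizer which solves \eqref{eq:main}. It is zero by Theorem \ref{thm:main}(i), so $J_\lambda\geqslant0$. The case $\lambda=\lambda_*$ follows by taking a limit.

If a nonconstant $f$ gives equality, then $f/n$ minimizes $J_\lambda$. It therefore solves \eqref{eq:main} after a constant is added, and Theorem \ref{thm:main}(i) applies. The converse follows from Beckner's theorem.
\end{proof}

For optimality, we make $J_\lambda$ negative on the sphere. We then shrink the cross-sections of the sphere, which restores coercivity and changes $J_\lambda$ very little on the test function.

\begin{lemma}\label{lem:negative}
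Let $\lambda>(n-1)!\min\{r_1,1\}$. Then there is a smooth zonal function $v$ on $\Sp^n$, constant near each pole, with $J_\lambda(v)<0$.
\end{lemma}

\begin{proof}
If $\lambda>(n-1)!\,r_1$, then for small $t>0$,
\[J_\lambda(tx)=\frac{t^2}2\,(n!\,r_1-n\lambda)\int x^2+O(t^3)<0 .\]

If $\lambda>(n-1)!$, let $U_t=-\log(\cosh t-x\sinh t)$ and $v_t=U_t-\int U_t$. The functions $\log(1-x\tanh t)$ are bounded in $L^2$. Hence $v_t$ is bounded in $L^2$, and $-\int U_t=\log\cosh t+O(1)$. Since $\int\e^{nU_t}=1$, Beckner's theorem gives
\[E_t:=\frac12\int v_tP_\bb v_t=\frac{(n-1)!}n\log\int\e^{nv_t}=-(n-1)!\int U_t\longrightarrow\infty .\]
As $r_k\to1$, for every $\eta>0$ we have $\frac12\int v_tPv_t\leqslant(1+\eta)E_t+C_\eta$. For small $\eta$ it follows that
\[J_\lambda(v_t)\leqslant\Big(1+\eta-\frac\lambda{(n-1)!}\Big)E_t+C_\eta\longrightarrow-\infty .\]

In both cases we have a smooth zonal $v$ with $J_\lambda(v)<0$. Let $\chi$ be a smooth cutoff, equal to $1$ near $0$ and supported in $[0,1)$. Subtract $\chi(\theta/\delta)(v-v|_{\theta=0})$ from $v$, and do the same at the other pole. The $j$-th derivatives of these corrections are $O(\delta^{1-j})$, and they are supported on a set of measure $O(\delta^n)$. So the corrections tend to zero uniformly and in $H^m$, and $J_\lambda$ stays negative for small $\delta$.
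\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:main}(ii)]
Take $v$ from Lemma \ref{lem:negative}, and fix $\varepsilon\in(0,1)$ with $\lambda\varepsilon^{n-1}<(n-1)!$. For small $\delta>0$, choose a smooth function $\varphi:[0,\pi]\to[\varepsilon,1]$ that is symmetric about $\pi/2$, nondecreasing on $[0,\pi/2]$, equal to $\varepsilon$ near $0$, and equal to $1$ on $[\delta,\pi-\delta]$. Define
\[g_\delta=\varphi(\theta)^2d\theta^2+\varepsilon^2\sin^2\theta\;g_{\Sp^{n-1}}.\]
Near the poles this is a round metric of radius $\varepsilon$, so it is a smooth metric on the $n$-sphere. Its sectional curvatures lie between the radial and tangential ones, which are
\[\frac1{\varphi^2}+\frac{\cot\theta}{\varphi^3}\frac{d\varphi}{d\theta}\geqslant1\qquad\text{and}\qquad\frac{1-\varepsilon^2\varphi^{-2}\cos^2\theta}{\varepsilon^2\sin^2\theta}\geqslant\frac1{\varepsilon^2}>1 .\]
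Its volume is at most $\varepsilon^{n-1}\Vol(\Sp^n)$. By Lemma \ref{lem:coercive}, the functional $J_\lambda$ of $g_\delta$ has a minimizer $u$ which solves \eqref{eq:main}.

For small $\delta$, the function $v$ is constant on $[0,2\delta]$ and on $[\pi-2\delta,\pi]$. So $Pv$ is the same function of $\theta$ for $g_\delta$ as for the round metric. The normalized measure of $g_\delta$ has density $\varphi/\int_{\Sp^n}\varphi$ with respect to the round one, and this density tends to $1$ in $L^1$ as $\delta\to0$. Hence $J_\lambda(v)<0$ also for $g_\delta$ when $\delta$ is small. Then $J_\lambda(u)<0$, so $u$ is not constant.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem \ref{thm:four}(ii)]
We may again assume that $\kappa=1$. For $\lambda_1>-4$, the statement is Theorem \ref{thm:main}(ii) with $n=4$. For $\lambda_1\leqslant-4$, choose $\tau\in(0,1)$ slightly less than $4/|\lambda_1|$, so that
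\[0<4+\tau\lambda_1<\tau^2\lambda_2 .\]
By the previous case, there is a metric $g$ with sectional curvature at least $1$ that carries a nonconstant solution for the parameters $(\tau\lambda_1,\tau^2\lambda_2)$. The same function solves \eqref{eq:four} with parameters $(\lambda_1,\lambda_2)$ for the metric $\tau g$, whose sectional curvature is at least $1/\tau>1$.
\end{proof}

\end{document}
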